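\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Coro}[Th]{Corollary}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\lambda}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\qed}{\hfill$\Box$\vspace{3mm}}

\begin{document}
\title{Mixing of the KdV flow with white noise data on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Killip, Murphy and Visan constructed the KdV flow on the line for white noise
initial data and showed that it preserves white noise. We prove that this flow
is ergodic, and in fact mixing of all orders in space and time jointly. The
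proof rests on an evolution equation for squared eigenfunctions of the
Schr\"odinger operator. We also show that the eigenvalues are
conserved and that every eigenfunction travels with the asymptotic velocity
$-4\la-1/\gamma(\la)$, where $\la$ is its eigenvalue and $\gamma$ is the
Lyapunov exponent.

\vspace{0.3cm}
\noindent{\em Mathematics Subject Classification 2020:} 35Q53, 37A25, 37K10, 60H25

\vspace{0.1cm}
\noindent{\em Keywords:} KdV, white noise, mixing, Anderson localization
\end{abstract}

\section{Introduction}

In this paper we determine the long time statistics of the
\emph{Korteweg--de Vries equation} (KdV) on the line,
\begin{equation}\label{KdV}
q_t-6qq_x+q_{xxx}=0,\qquad q|_{t=0}=q_0,
\end{equation}
when $q_0$ is \emph{white noise}, that is, the derivative of a standard
two-sided Brownian motion. Denote the law of $q_0$ by $\mu$. It is the Gibbs
state of the conserved quantity $\frac12\int q^2$.

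Killip, Murphy and Visan \cite{KMV} constructed a global solution $q(t)$ of
\eqref{KdV} for $\mu$-almost every $q_0$ and proved that $q(t)$ has law $\mu$
for every $t$ (see Appendix B). Throughout, $q(t)$ is this solution. One thus
has a measure preserving flow, and the basic question is whether it is ergodic.
Put $\tau_xq:=q(\cdot+x)$. Our main result is the following.

\begin{Th}\label{Th:mix}
For any $r\ge1$ and $F_0,\dots,F_r\in L^\infty(\mu)$,
\[
\E\prod_{j=0}^rF_j\big(\tau_{x_j}q(t_j)\big)\longrightarrow
\prod_{j=0}^r\int F_j\,d\mu
\quad\text{as}\quad\min_{i\ne j}\big(|t_i-t_j|+|x_i-x_j|\big)\to\infty .
\]
In particular, the KdV flow is ergodic and mixing of all orders with respect
to $\mu$.
\end{Th}

Birkhoff's theorem and the Cameron--Martin theorem then give

\begin{Coro}
\begin{itemize}
\item[(i)] For $F\in L^1(\mu)$ one has
$\frac1T\int_0^TF(q(t))\,dt\to\int F\,d\mu$ almost surely as $T\to\infty$. Every
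measurable conserved quantity is almost surely constant.
\item[(ii)] If the law of the initial data is absolutely continuous with respect
to $\mu$, then the law of the solution converges to $\mu$ on every measurable
set as $t\to\pm\infty$. This applies to white noise plus any fixed function in
$L^2(\R)$.
\end{itemize}
\end{Coro}

\begin{Rem}
On the circle white noise is also invariant \cite{QV,Oh}, but the flow is not
ergodic: each periodic eigenvalue is conserved, and all solutions are almost
periodic in time \cite{KT}.
\end{Rem}

The mechanism behind Theorem \ref{Th:mix} is the motion of the eigenfunctions of
$L(t):=-\partial_x^2+q(t)$. For fixed $t$ this operator almost surely has simple
pure point spectrum, with eigenvalues dense in $\R$. Denote by $\psi_\la(t,x)$
the real normalized eigenfunctions. Their rate of decay is the Lyapunov exponent
\begin{equation}\label{gamma}
\gamma(\la)=\frac{\int_0^\infty s^{1/2}e^{-2\la s-s^3/6}\,ds}
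{2\int_0^\infty s^{-1/2}e^{-2\la s-s^3/6}\,ds}.
\end{equation}

\begin{Th}\label{Th:vel}
There is a random set $\mathcal T\subseteq\R$ of full Lebesgue measure,
containing any given time almost surely, such that the following holds with
probability one.
\begin{itemize}
\item[(i)] For all $t\in\mathcal T$, the operators $L(t)$ and $L(0)$ have the
same eigenvalues.
\item[(ii)] For every eigenvalue $\la$, as $t\to\pm\infty$ in $\mathcal T$,
\[
\frac1t\int x\,\psi_\la(t,x)^2\,dx\longrightarrow
v(\la):=-4\la-\frac1{\gamma(\la)} .
\]
\end{itemize}
\end{Th}

\begin{Rem}
As $\la\to-\infty$ one has $v(\la)\sim-4\la$, the speed of a free soliton. As
$\la\to+\infty$ one has $v(\la)\sim-12\la$, the group velocity of linear waves
of frequency $2\sqrt\la$. We obtain no rate of convergence in either theorem.
\end{Rem}

Our description of this motion is related to the idea used by Kappeler, Perry, Shubin and Topalov
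\cite{KPST} for smooth solutions that grow at infinity. Following Lax
\cite{Lax}, they replace the third-order operator of the Lax pair by a
first-order one, and transport solutions of $L\psi=\la\psi$ by
\begin{equation}\label{QL}
\psi_t=Q_\la\psi,\qquad Q_\la:=(4\la+2q)\partial_x-q_x .
\end{equation}
This \emph{Q-L pair} treats one value of $\la$ at a time and needs no decay of
$q$. For white noise the products in \eqref{QL} are not classically defined.
However, $q$ can be eliminated from the equation for $\psi^2$:
\begin{equation}\label{cont}
(\psi^2)_t=-(\psi^2)_{xxx}+6(\psi_x^2+\la\psi^2)_x .
\end{equation}
We show that \eqref{cont} holds for white noise. It implies that two
eigenfunctions can overtake each other in one direction only, and this leads to
Theorem \ref{Th:vel}.

Now the vector field $(\psi_\la^2)_x$ moves the eigenfunction $\psi_\la$, and
changes the potential appreciably only where $\psi_\la$ is concentrated.
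Formally it commutes with KdV. By Theorem \ref{Th:vel}, an eigenfunction that
starts near the origin is unlikely to be found near a prescribed distant point
of space-time. Hence weak limits of distant observables are annihilated by all
these vector fields. A superposition of them generates translations, so the weak
limits are translation invariant, and therefore constant. We carry this out with
Green's functions, without constructing the flows of these vector fields.

\vspace{0.1cm}
\emph{Related work:} Ergodic properties of infinite Hamiltonian systems are
classical for hard rods \cite{Si,AGL} and harmonic crystals \cite{LL}. McKean
and Vaninsky \cite{MV} conjectured ergodicity for nonlinear wave equations on
the line, and McKean \cite{McK} treated the sinh-Gordon equation. For
discrete-time analogues of KdV see Croydon and Sasada \cite{CS}. For
\eqref{KdV}, to our knowledge, the best previous result is the invariance
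theorem of \cite{KMV}, and even ergodicity was open. Effective velocities go
back to the kinetic theory of soliton gases \cite{El}. They were established
for the box-ball system in \cite{FNRW}, and for the Toda lattice in thermal
equilibrium by Aggarwal \cite{Ag}, who also follows localized eigenfunctions of
the Lax operator. That work is the closest to Theorem \ref{Th:vel}; it relies on
an asymptotic scattering relation, which we do not use.

Several tools are borrowed. Gradients of spectral quantities as commuting vector
fields appear in \cite{MT}, and $(\psi_\la^2)_x$ is the infinitesimal form of
double commutation \cite{GT}. The use of the diagonal Green's function at low
regularity is due to Killip and Visan \cite{KV}. The functional in Proposition
\ref{Prop:order} is of interaction Morawetz type (cf.\ \cite{PV}). Deducing
mixing from invariance properties of weak limits is familiar in hyperbolic
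dynamics \cite{Ba}.

\section{Preliminaries}

Test functions are real, $\pr{\cdot}{\cdot}$ is the bilinear pairing, and a
prime denotes $\partial_x$. Let $q=B'$ with $B$ real and continuous. Solutions
of $-\psi''+q\psi=z\psi$ are defined through the first-order system for
$(\psi,\psi'-B\psi)$ and are of class $C^1$. The transfer matrix of
$(\psi,\psi')$ across an interval depends continuously on the increments of $B$
there. Weyl's theory applies \cite{EGNT}.

Assume that both ends are in the limit point case. This is so for periodic $q$,
and almost surely for white noise. For $z\notin\R$ let $\psi_\pm$ be solutions
which are square integrable at $\pm\infty$, with
$\psi_-'\psi_+-\psi_-\psi_+'=1$. The Green's function is
$G_z(x,y)=\psi_-(x)\psi_+(y)$ for $x\le y$. Put
\[
m_\pm:=\pm\psi_\pm'/\psi_\pm,\qquad g_z:=\psi_+\psi_-,\qquad h_z:=\psi_+'\psi_-' .
\]
For fixed $x$ these are Herglotz functions of $z$, and
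\begin{gather}
g=-\frac1{m_++m_-},\qquad g'=(m_+-m_-)g,\qquad
h=-m_+m_-g=\frac{g'^2-1}{4g},\label{alg}\\
\pm m_\pm'=q-z-m_\pm^2,\qquad g''=2(q-z)g+2h,\label{ric}\\
|\psi_\pm(x)|^2\im m_\pm(x)=\im z\int_{\pm(y-x)>0}|\psi_\pm(y)|^2\,dy.\label{imm}
\end{gather}
For white noise, periodic or not, $m_\pm,g,g',h$ have moments of all orders
(Lemma \ref{Lem:local}).

Let $H$ be a Herglotz function with representing measure $\sigma$, and let $I$
be a compact interval. For $\la\in I$ and $0<\eta\le1$,
\begin{equation}\label{herg}
\eta|H(\la+i\eta)|+\int_I\im H(s+i\eta)\,ds+\sigma(I)\le C_I|H(i)|,
\end{equation}
and $-i\eta H(\la+i\eta)\to\sigma(\{\la\})$ as $\eta\downarrow0$.

Set $\rho_\la:=\psi_\la^2$ and $\kappa_\la:=\psi_\la'^2$ if $\la$ is an
eigenvalue, and $\rho_\la=\kappa_\la=0$ otherwise. When the spectrum is pure
point, the representing measures of $g_z(x)$ and $h_z(x)$ are
$\sum_\la\rho_\la(x)\delta_\la$ and $\sum_\la\kappa_\la(x)\delta_\la$. The
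eigenfunction expansion also gives, as $z$ tends nontangentially to an
eigenvalue $\la$,
\begin{equation}\label{res}
(\la-z)G_z(x,y)\to\psi_\la(x)\psi_\la(y),
\end{equation}
both pointwise and in $L^2(dy)$.

We now turn to periodic potentials. Let $\T:=\R/2\ell\mathbb Z$, $\ell\ge1$; the
operator $L$ still acts on the line. By the resolvent series, $q\mapsto g_z$ is
a smooth map from the real space $H^{-1}(\T)$ to $H^1(\T)$ (cf.\ \cite{KV}).
Hence
\[
X_z(q):=g_z'
\]
is a smooth complex vector field on $H^{-1}(\T)$. We write $X_zH$ for the
derivative of $H$ along $X_z$, extending differentials complex linearly. The
following classical identity expresses the Q-L pair of this vector field.

\begin{Lemma}\label{Lem:QL}
For distinct $z,w\notin\R$,
\begin{equation}\label{Xg}
X_wg_z=\frac{g_w'g_z-g_wg_z'}{2(z-w)}=\frac{\Lambda_{w,z}'}{2(z-w)^2},\qquad
\Lambda_{w,z}:=g_wh_z+h_wg_z-\tfrac12g_w'g_z' .
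\end{equation}
In particular, the vector fields $X_z$ commute.
\end{Lemma}

\emph{Proof.} By continuity we may assume that $q$ is smooth. Let
$Q:=(\frac12g_w'-g_w\partial_x)/(2(z-w))$. From
$g_w'''=4(q-w)g_w'+2q'g_w$ one gets $(L-z)Q\psi=-g_w'\psi$ whenever
$L\psi=z\psi$. Since $Q\psi_\pm$ decays at $\pm\infty$, it is the variation of
$\psi_\pm$ in the direction $g_w'$, up to a multiple of $\psi_\pm$. The
variations $Q\psi_\pm$ leave the Wronskian unchanged. Thus
$X_wg_z=\psi_-Q\psi_++\psi_+Q\psi_-$, which is the first formula. The second
follows from \eqref{ric} and $h_z'=(q-z)g_z'$. As \eqref{Xg} is symmetric in $z$
and $w$, the fields commute. \qed

\begin{Lemma}\label{Lem:div}
Let $q$ be white noise on $\T$. If $H\in C^1(H^{-1}(\T))$, and $H(q)$ and
$X_zH(q)$ are square integrable, then $\E\,X_zH=0$.
\end{Lemma}

\emph{Proof.} The functional $A:=\int_\T(2g_z)^{-1}=-\int_\T m_+$ is translation
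invariant. Its gradient is $g_z$, because varying \eqref{ric} gives
$(g\,\delta m_+)'=g\,\delta q+\delta m_+$.

Let $\pi_N$ be the projection onto the Fourier modes of index at most $N$ in
modulus. Suppose first that $H$ is a $C_0^\infty$ function of $\pi_Nq$. The
vector field $\partial_x\nabla H$ on the range of $\pi_N$ is divergence free. So
Gaussian integration by parts gives
\[
\E\,X_zH=-\E\pr{\nabla A}{\partial_x\nabla H}
=-\E\big[A\pr{q}{\partial_x\nabla H}\big]
=\frac d{ds}\Big|_{s=0}\E\big[A(q)H(\tau_sq)\big]=0 .
\]
By approximation, this holds for $C_0^1$ functions of $\pi_Nq$.

In general, apply it to $H_R\circ\pi_N$, where
$H_R(q):=\theta(\|q\|_{H^{-3/4}}^2/R)H(q)$ and $\theta\in C_0^\infty(\R)$ equals
$1$ near $0$. Balls of $H^{-3/4}$ are compact in $H^{-1}$, so $H$ and its
differential are bounded on them. Also $q\in H^{-3/4}$ almost surely. Dominated
convergence as $N\to\infty$ gives $\E\,X_zH_R=0$. The term in which the
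derivative falls on the cutoff is at most $CR^{-1/2}|H|\,\|g_z'\|_{L^2}$. Let
$R\to\infty$. \qed

The solution $q(t)$ is an iterated limit of periodic solutions $q_{k,\ell}(t)$ of
\begin{equation}\label{Hk}
q_t=\re\big(16k^5X_{-k^2}(q)+4k^2q'\big),
\end{equation}
first as $\ell\to\infty$ and then as $k\to\infty$ (Theorem \ref{Th:KMV}). The
law of the process $q_{k,\ell}$ is invariant under shifts in $t$ and in $x$.
Hence so is the law of the process $q$. We write $g_z(t)$, $\rho_\la(t)$, and so
on for the objects associated with $q(t)$; if no time is indicated, it is $0$.

\begin{Prop}\label{Prop:id}
Let $\eta:=\im z>0$ and $\chi\in C_0^\infty(\R)$.
\begin{itemize}
\item[(a)] For every $t$, almost surely,
\begin{equation}\label{green}
\pr{g_z(t)-g_z(0)}{\chi}=\int_0^t\Big(\pr{g_z(s)}{\chi'''}
-6\pr{h_z(s)+zg_z(s)}{\chi'}\Big)ds .
\end{equation}
\item[(b)] Let $t_0,\dots,t_r\in\R$, $f_0,\dots,f_r\in C_0^\infty(\R)$, and
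$S:=\sum_j\pr{q(t_j)}{f_j}$. Then
\begin{equation}\label{ibp}
\E\Big[e^{iS}\Big(2i\eta\pr{\overline{g_z}}{\chi}\sum_j\pr{g_z(t_j)}{f_j'}
+\pr{\im(g_z'\overline{g_z})}{\chi}\Big)\Big]=0 .
\end{equation}
\end{itemize}
\end{Prop}

\emph{Proof.} $(a)$ By Lemma \ref{Lem:QL}, for large $k$ the periodic solutions
of \eqref{Hk} satisfy
\[
\partial_tg_z=\tfrac12(\mathcal F_k+\mathcal F_{\bar k})',\qquad
\mathcal F_k:=\frac{8k^5}{(z+k^2)^2}\Lambda_{-k^2,z}+4k^2g_z .
\]
Pair this with $\chi$ and integrate in time. By Lemma \ref{Lem:conv} the
resulting identity passes to the limit $\ell\to\infty$. For white noise on the
line, Lemma \ref{Lem:k} gives, in the notation introduced there,
\[
8k\Lambda_{-k^2,z}=4h_z-(4k^2+2q)g_z+\partial_xo(1)+o(1).
\]
Hence, after pairing with a test function, $\mathcal F_k$ and
$\mathcal F_{\bar k}$ converge in $L^1(\mu)$ to
\[
4h_z+(8z-2q)g_z=-g_z''+6(h_z+zg_z).
\]
The approximating solutions have law $\mu$ at each time. So we may replace
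$\mathcal F_k$ and $\mathcal F_{\bar k}$ by this limit, at the cost of an error
tending to $0$ in $L^1$. Another application of Lemma \ref{Lem:conv} gives
\eqref{green}.

$(b)$ The time $t$ map $\Phi_t$ of \eqref{Hk} is that of the smooth vector field
$\re(16k^5X_{-k^2})$, followed by a translation. By Lemma \ref{Lem:QL},
$D\Phi_t\,X_z=X_z\circ\Phi_t$. Therefore, in the periodic setting,
\[
X_zS=-\sum_j\pr{g_z(t_j)}{f_j'},\qquad
X_zg_{\bar z}=-\frac{\im(g_z'\overline{g_z})}{2\eta}.
\]
Lemma \ref{Lem:div} with $H=\pr{g_{\bar z}}{\chi}e^{iS}$ gives \eqref{ibp} for
$q_{k,\ell}$. Lemma \ref{Lem:conv} allows us to take both limits. \qed

\section{Proof of Theorem \ref{Th:mix}}

We first let $\eta\downarrow0$ in \eqref{ibp}, which isolates the individual
eigenfunctions. Fix a continuous, compactly supported function $\varphi\ge0$,
and put
\[
P_\la(x):=\int_{-\infty}^x\rho_\la,\qquad
J(x):=\sum_\la\varphi(\la)P_\la(x)\big(1-P_\la(x)\big).
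\]
The process $J$ is stationary, and by Lemma \ref{Lem:loc}
\[
\E J(0)=\iint_{x<0<y}\E\sum_\la\varphi(\la)\rho_\la(x)\rho_\la(y)\,dx\,dy<\infty .
\]

\begin{Lemma}\label{Lem:slide}
In the notation of Proposition \ref{Prop:id},
\begin{equation}\label{slide}
2i\sum_j\E\Big[e^{iS}\sum_\la\varphi(\la)\pr{\rho_\la}{\chi}
\pr{\rho_\la(t_j)}{f_j'}\Big]=\E\big[e^{iS}\pr{J}{\chi'}\big].
\end{equation}
\end{Lemma}

\emph{Proof.} Take $z=\la+i\eta$ in \eqref{ibp} and integrate against
$\varphi(\la)\,d\la$. For Herglotz functions $H_1,H_2$ with measures
$\sigma_1,\sigma_2$,
\begin{equation}\label{wiener}
\eta\int\varphi(\la)\overline{H_1(z)}H_2(z)\,d\la\to
\pi\sum_\la\varphi(\la)\sigma_1(\{\la\})\sigma_2(\{\la\}),
\end{equation}
and the left side is bounded by $C|H_1(i)H_2(i)|$ for $\eta\le1$. Indeed, up to
a term of size $O(|H_j(i)|)$, the function $H_j$ is the Cauchy transform of the
restriction of $\sigma_j$ to a bounded neighborhood of the support of $\varphi$.
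The kernel $\eta\int\varphi(\la)(a-\bar z)^{-1}(b-z)^{-1}d\la$ is bounded by
$\pi\sup\varphi$. It tends to $\pi\varphi(a)$ if $a=b$, and to $0$ otherwise.
Formula \eqref{wiener} and dominated convergence give the limit of the first
term in \eqref{ibp}.

For the second term, fix $x$ and put
$\alpha_\pm:=\eta\int_{\pm(y-x)>0}|G_z(x,y)|^2dy$. By \eqref{alg} and
\eqref{imm},
\[
\alpha_++\alpha_-=\im g_z,\qquad\alpha_+-\alpha_-=\im(g_z'\overline{g_z}).
\]
Rescale by $\eta$ near each eigenvalue. Then \eqref{res} and Fatou's lemma give
\begin{align*}
\liminf_{\eta\downarrow0}\int\varphi\,\alpha_-\,d\la&\ge
\pi\sum_\la\varphi(\la)\rho_\la P_\la,\\
\liminf_{\eta\downarrow0}\int\varphi\,\alpha_+\,d\la&\ge
\pi\sum_\la\varphi(\la)\rho_\la(1-P_\la).
\end{align*}
As the spectrum is pure point, the sum of the two integrals converges to the sum
of the right sides. So each integral converges to its lower bound, and
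\[
\int\varphi\,\im(g_z'\overline{g_z})\,d\la\to
\pi\sum_\la\varphi(\la)\rho_\la(1-2P_\la)=\pi J'(x).
\]
By \eqref{herg} the left side is dominated by $C|g_i(x)|$. This proves
\eqref{slide}. \qed

The next lemma will be proved in Section \ref{Sec:motion}.

\begin{Lemma}\label{Lem:escape}
For any $K>0$, as $|t|+|x|\to\infty$,
\[
\E\sum_\la\varphi(\la)\int_{-K}^K\rho_\la(0,y)\,dy
\int_{x-K}^{x+K}\rho_\la(t,y)\,dy\to0 .
\]
\end{Lemma}

\noindent\emph{Proof of Theorem \ref{Th:mix}.} Linear combinations of the
functions $e^{i\pr qf}$, $f\in C_0^\infty(\R)$, are dense in $L^1(\mu)$.
Approximating the $F_j$ one after another, we may assume that
$F_j=e^{i\pr q{f_j}}$. Consider a sequence of configurations $(t_j^n,x_j^n)$
whose mutual distances tend to infinity. By stationarity we may assume that
$(t_0^n,x_0^n)=(0,0)$. Let $\Theta$ be a weak $L^2$ limit point of
\[
\Theta_n:=\prod_{j=1}^rF_j\big(\tau_{x_j^n}q(t_j^n)\big).
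\]
By induction on $r$, it suffices to prove that
\begin{equation}\label{goal}
\E\big[\Theta e^{i\pr{q_0}f}\big]=\E\,\Theta\cdot\E\,e^{i\pr{q_0}f}
\qquad\text{for all }f\in C_0^\infty(\R).
\end{equation}

Apply \eqref{slide} with $e^{iS}=\Theta_ne^{i\pr{q_0}f}$. By Lemma
\ref{Lem:escape}, the terms with $j\ge1$ tend to zero. Thus
\[
2i\,\E\Big[\Theta e^{i\pr{q_0}f}\sum_\la\varphi(\la)\pr{\rho_\la}{\chi}
\pr{\rho_\la}{f'}\Big]=\E\big[\Theta e^{i\pr{q_0}f}\pr J{\chi'}\big].
\]
Choose $\chi$ with $\chi(0)=1$, replace it by $\chi(\cdot/R)$, and let
$R\to\infty$. By the mean ergodic theorem,
$R^{-1}\int\chi'(x/R)J(x)\,dx$ converges in $L^1$ to $\E J(0)\int\chi'=0$. On
the left, dominated convergence applies. Hence, for every $\varphi$,
\begin{equation}\label{inv}
\E\Big[\Theta e^{i\pr{q_0}f}\sum_\la\varphi(\la)\pr{\rho_\la}{f'}\Big]=0 .
\end{equation}

By the resolvent identity,
$g_z-g_w=\sum_\la\big((\la-z)^{-1}-(\la-w)^{-1}\big)\rho_\la$, and this series
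is dominated by $C_{z,w}\im g_i$. So \eqref{inv} shows that
\[
c:=\E\big[\Theta e^{i\pr{q_0}f}\pr{g_z}{f'}\big]
\]
does not depend on $z\notin\R$. By Lemma \ref{Lem:k},
$-4k^3\pr{g_{-k^2}}{f'}\to\pr{q_0}{f'}$ in $L^1$. Therefore $k^3c$ has a finite
limit. It follows that $c=0$, and then that
\[
\E\big[\Theta e^{i\pr{q_0}f}\pr{q_0}{f'}\big]=0 .
\]
Applied to the translates of $f$, this says that
$\E[\Theta e^{i\pr{\tau_yq_0}f}]$ is independent of $y$. White noise is mixing
under translations, so letting $y\to\infty$ gives \eqref{goal}. \qed

\section{Spectral invariance}

In this section we establish \eqref{cont} and prove Theorem
\ref{Th:vel}$\,(i)$. By Lemma \ref{Lem:loc} and stationarity, almost surely all
eigenfunctions of $L(0)$ satisfy $\int|x|\rho_\la<\infty$.

Let $\mathcal T$ be the set of times $t$ with the following three properties.
The potential $q(t)$ has a continuous primitive and satisfies the conclusions of
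Theorem \ref{Th:pp}. All its eigenfunctions satisfy
$\int|x|\rho_\la(t)<\infty$. Finally, \eqref{green} holds for all $z$ and $\chi$
in fixed countable dense sets. Each given $t$ lies in $\mathcal T$ almost
surely. By Fubini's theorem, almost surely $\mathcal T$ has full measure, and
$g_i$, $h_i$ are locally integrable in $(t,x)$. Then \eqref{green} extends by
continuity to all $z$ and $\chi$, for $t\in\mathcal T$.

\vspace{0.2cm}
\noindent\emph{Proof of statement $(i)$ of Theorem \ref{Th:vel}.} Multiply
\eqref{green} by $-i\eta$ and let $z=\la+i\eta\to\la$. By \eqref{herg} and
dominated convergence, for all $\la\in\R$ and $t\in\mathcal T$,
\begin{equation}\label{weak}
\pr{\rho_\la(t)-\rho_\la(0)}\chi=\int_0^t\Big(\pr{\rho_\la(s)}{\chi'''}
-6\pr{\kappa_\la(s)+\la\rho_\la(s)}{\chi'}\Big)ds .
\end{equation}
Let $b(s,x)$ be one plus the oscillation on $[x-1,x+1]$ of a primitive of
$q(s)$. By Lemma \ref{Lem:local},
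\begin{equation}\label{kap}
\kappa_\la(s,x)\le C_\la\int_x^{x+1}b(s,y)^3\rho_\la(s,y)\,dy,
\end{equation}
where $C_\la$ is locally bounded in $\la$. Take the test function
$\chi(\cdot/R)$ in \eqref{weak}, with $\chi(0)=1$ and $\chi$ supported in
$[-1,1]$. Since $\int\rho_\la(s)\le1$, the integrand is bounded by
\[
C_\la R^{-1}\sup_{|y|\le R+1}b(s,y)^3 .
\]
This supremum has expectation $O(R^{1/2})$, because its square has expectation
$O(R)$. So, almost surely, the right side of \eqref{weak} tends to $0$ along
$R=2^n$, for all $t$ and $\la$. We conclude that
$\int\rho_\la(t)=\int\rho_\la(0)$ for all $t\in\mathcal T$ and all $\la$. This
integral is $1$ if $\la$ is an eigenvalue, and $0$ otherwise. \qed

\section{Motion of the eigenfunctions}\label{Sec:motion}

Take as sample space the space of paths $\omega=q(\cdot)$. Spatial translations
act ergodically on it, because the path is a function of $q_0$. Define a measure
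$\nu$ on pairs $(\omega,\la)$ by
\[
\int H\,d\nu:=\E\sum_\la\rho_\la(0,0)H(\omega,\la).
\]
By Lemma \ref{Lem:mean}, its $\la$-marginal is locally finite and absolutely
continuous. Below, $\nu$ is always restricted to $\la\in I$, where $I$ is an
arbitrary compact interval.

Let $a_\la(x)$ and $\tilde a_\la(x)$ be nonnegative functions of
$(\tau_x\omega,\la)$. Stationarity in $x$ and Fubini's theorem give the mass
transport identity
\begin{equation}\label{mt}
\E\sum_\la a_\la(0)\int\tilde a_\la(x)\,dx
=\E\sum_\la\tilde a_\la(0)\int a_\la(x)\,dx .
\end{equation}
Call $H(\omega,\la)$ \emph{invariant} if it is unchanged by spatial translations
of $\omega$. For invariant $H\ge0$, Theorem \ref{Th:vel}$\,(i)$ and \eqref{mt}
with $a=\rho(0,\cdot)$, $\tilde a=H\rho(t,\cdot)$ give
\[
\int H\,d\nu=\E\sum_\la\rho_\la(t,0)H .
\]
Together with stationarity in $t$, this shows that \emph{time shifts preserve
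the $\nu$-integrals of invariant functions}. Moreover, an invariant property
that holds $\nu$-almost everywhere holds almost surely for all eigenvalues. To
see this, let $H$ be the indicator of its failure, and integrate
$\E\sum_\la\rho_\la(0,x)H=0$ over $x$.

Introduce
\begin{gather*}
x_\la(t):=\int x\rho_\la(t,x)\,dx,\qquad
D_\la(t):=\int|x-x_\la(t)|\rho_\la(t,x)\,dx,\\
U_\la(t):=-6\big(\la+\|\psi_\la'(t)\|_{L^2}^2\big).
\end{gather*}
The functions $D_\la(t)$ and $U_\la(t)$ are invariant. Hence
$(\la,D_\la(t),U_\la(t))$ is a stationary process under $\nu$.

\begin{Lemma}\label{Lem:LLN}
Almost surely, for every eigenvalue $\la$:
\begin{itemize}
\item[(a)] $\|\psi_\la'(t)\|_{L^2}^4$ is locally integrable in $t$, and
$D_\la(n)/n\to0$ as $n\to\pm\infty$ in $\mathbb Z$;
\item[(b)] $x_\la(t)=x_\la(0)+\int_0^tU_\la(s)\,ds$ for $t\in\mathcal T$;
\item[(c)] $x_\la(t)/t$ has a finite limit $V_\la$ as $|t|\to\infty$ in
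$\mathcal T$.
\end{itemize}
The conditional mean of $V_\la$ given $\la$, with respect to $\nu$, is $v(\la)$.
\end{Lemma}

\emph{Proof.} By \eqref{kap} and Jensen's inequality,
$\|\psi_\la'\|_{L^2}^4\le C\int b^6\rho_\la$. By \eqref{mt} and \eqref{herg},
the $\nu$-integral of the right side is at most
$C\E[b(0,0)^6|g_i(0,0)|]<\infty$. Also $D_\la(0)\le2\int|x|\rho_\la$, which is
$\nu$-integrable by Lemma \ref{Lem:loc}. Stationarity and the Borel--Cantelli
lemma give $(a)$.

For $(b)$, use the test function $x\chi(x/R)$ in \eqref{weak} and let
$R\to\infty$. Statement $(c)$ follows from Birkhoff's theorem, which also shows
that $V_\la$ and $U_\la(0)$ have the same conditional mean given $\la$. By
\eqref{mt},
\[
\int\varphi(\la)\|\psi_\la'\|_{L^2}^2\,d\nu=\E\sum_\la\varphi(\la)\kappa_\la(0,0).
\]
So, by Lemma \ref{Lem:mean}, this conditional mean is
$-6\la-6\big(\frac1{6\gamma(\la)}-\frac\la3\big)=v(\la)$. \qed

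It remains to show that $V_\la$ depends on $\la$ only. This follows from a
monotonicity formula.

\begin{Prop}\label{Prop:order}
Almost surely, for any two eigenvalues $\la_1<\la_2$, the function
\[
M(t):=\iint_{x<y}\rho_{\la_1}(t,x)\rho_{\la_2}(t,y)\,dx\,dy
\]
satisfies
\begin{equation}\label{mor}
M(t)-M(0)=-12(\la_2-\la_1)\int_0^t\!\!\int\rho_{\la_1}\rho_{\la_2}\,dx\,ds,
\qquad t\in\mathcal T .
\end{equation}
Consequently, $V_{\la_1}\ge V_{\la_2}$.
\end{Prop}

\emph{Proof.} We write the index $j$ for $\la_j$, and a superscript
$\varepsilon$ for mollification in $x$. By \eqref{weak} and Lemma
\ref{Lem:LLN}$\,(a)$,
\[
\partial_tP_j^\varepsilon=-(\rho_j^\varepsilon)''
+6(\kappa_j^\varepsilon+\la_j\rho_j^\varepsilon),
\]
and the right side and its $x$-derivatives lie in $L^1_{loc}(\R;L^1(\R))$. Hence
\[
\frac d{dt}\int P_1^\varepsilon\rho_2^\varepsilon
=\int\big(\rho_2^\varepsilon\,\partial_tP_1^\varepsilon
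-\rho_1^\varepsilon\,\partial_tP_2^\varepsilon\big)
=6\int\big(\kappa_1^\varepsilon\rho_2^\varepsilon
-\kappa_2^\varepsilon\rho_1^\varepsilon
+(\la_1-\la_2)\rho_1^\varepsilon\rho_2^\varepsilon\big).
\]
Integrate in time. Since $\|\rho_j\|_{L^\infty}\le\|\psi_j'\|_{L^2}$, Lemma
\ref{Lem:LLN}$\,(a)$ allows us to let $\varepsilon\to0$. The Wronskian
$W:=\psi_1'\psi_2-\psi_1\psi_2'$ satisfies $W'=(\la_2-\la_1)\psi_1\psi_2$, so
\[
\int(\kappa_1\rho_2-\kappa_2\rho_1)=\int W(\psi_1\psi_2)'
=(\la_1-\la_2)\int\rho_1\rho_2 .
\]
This proves \eqref{mor}.

Suppose that $V_1<V_2$. By Lemma \ref{Lem:LLN}$\,(a)$, $(c)$ and Markov's
inequality, $M(n)\to1$ as $n\to+\infty$ and $M(n)\to0$ as $n\to-\infty$. This is
impossible, because $M$ is nonincreasing. \qed

\noindent\emph{Proof of statement $(ii)$ of Theorem \ref{Th:vel}.} For
$c\in\mathbb Q$ let $\theta_c\in[-\infty,\infty]$ be the supremum of the
eigenvalues $\la$ with $V_\la>c$. It is unchanged by spatial translations, hence
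almost surely constant. The $\la$-marginal of $\nu$ has no atoms, so almost
surely no $\theta_c$ is an eigenvalue. By Proposition \ref{Prop:order},
$V_\la>c$ holds if and only if $\la<\theta_c$. Thus $V_\la$ is a nonrandom
function of $\la$, and Lemma \ref{Lem:LLN} gives $V_\la=v(\la)$ for
$\nu$-almost every pair. This property is invariant, so it holds almost surely
for all eigenvalues. \qed

\noindent\emph{Proof of Lemma \ref{Lem:escape}.} Let $|t_n|+|x_n|\to\infty$. By
stationarity in $x$ and Markov's inequality, the quantity in the lemma is at
most
\begin{equation}\label{esc}
2K\int\varphi(\la)\min\Big\{1,
\frac{D_\la(t_n)}{(|x_\la(t_n)-x_n|-2K)_+}\Big\}\,d\nu .
\end{equation}
Passing to a subsequence, we may assume that either $t_n$ is bounded, or
$|t_n|\to\infty$ and $x_n/t_n\to c\in[-\infty,\infty]$. In both cases
$|x_\la(t_n)-x_n|\to\infty$ for $\nu$-almost every pair. In the first case this
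follows from Lemma \ref{Lem:LLN}$\,(b)$. In the second it holds whenever
$v(\la)\ne c$. The function $v$ is real analytic, and it is not constant since
$v(\la)<-4\la$. So $\{v=c\}$ is countable, hence $\nu$-null. Finally, the law of
$D_\la(t_n)$ under $\nu$ does not depend on $n$. Therefore \eqref{esc} tends to
$0$. \qed

\appendix
\section{Appendix: Estimates for the Schr\"odinger operator}

Here we prove the five lemmas on the operator $L$ that were used above. They do
not involve the KdV flow.

\begin{Lemma}\label{Lem:local}
Let $\Delta$ be $[x,x+1]$ or $[x-1,x]$, and put
$\beta:=1+|z|^{1/2}+\operatorname{osc}_\Delta B$. The transfer matrix across
$\Delta$ has norm at most $e^{C\beta}$, and every solution of $L\psi=z\psi$
satisfies
\[
|\psi(x)|^2+|\psi'(x)|^2\le C\beta^3\int_\Delta|\psi|^2 .
\]
With the corresponding choice of sign,
$|m_\pm(x)|+|\im m_\pm(x)|^{-1}\le C\beta^3/|\im z|$.
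\end{Lemma}

\emph{Proof.} Rescale a subinterval of $\Delta$ of length $\delta:=c/\beta$ to
unit length. The rescaled potential $\delta^2(q-z)$ has a primitive of size
$O(c)$. For a small absolute constant $c$, the rescaled solutions are therefore
$C^1$-close to linear functions, relative to the size of their Cauchy data.
Multiplying $O(\beta)$ transfer matrices gives the first claim. The subinterval
adjacent to $x$ gives
$\int_\Delta|\psi|^2\ge c'\delta(|\psi(x)|^2+\delta^2|\psi'(x)|^2)$, which is
the second. Together with \eqref{imm}, this yields
$1+|m_\pm|^2\le C\beta^3|\im m_\pm|/|\im z|$, and the last claim follows. \qed

For white noise $\beta$ has Gaussian tails. So by \eqref{alg} the variables
$m_\pm,g,g',h$ have all moments, with bounds independent of $x$ and of the period.

\begin{Lemma}\label{Lem:conv}
Let $q$ have law $\mu$. Let the $q_n$ have law $\mu$, or be periodic white
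noises with periods tending to infinity. Suppose that
$\pr{q_n}f\to\pr qf$ in probability for all $f\in C_0^\infty(\R)$. Then for all
$x$ and $z\notin\R$, the variables $m_\pm,g,g',h$ of $q_n$ converge to those of
$q$ in every $L^p$, $p<\infty$.
\end{Lemma}

\emph{Proof.} The primitives $B_n$ with $B_n(0)=0$ are tight in $C(\R)$. Hence
$B_n\to B$ locally uniformly in probability. The Weyl discs of a bounded
interval depend continuously on the primitive, and those of $q$ shrink to a
point as the interval grows. So $m_\pm$ converge in probability. Now use
\eqref{alg} and the moment bounds. \qed

In the next lemma $k\to\infty$ with $|\arg k|\le\pi/4$ and with $|\im k^2|$
bounded away from zero. The symbol $o(1)$ denotes a stationary continuous
process in $x$ which tends to $0$ in $L^p(\mu)$ for every $p<\infty$.

\begin{Lemma}\label{Lem:k}
At $z=-k^2$ one has $2kg=1+o(1)$, $kg'=o(1)$, and
\[
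4k^3g=2k^2-q+\partial_xo(1)+o(1),\qquad 8kh=-4k^2-2q+\partial_xo(1)+o(1).
\]
\end{Lemma}

\emph{Proof.} Put $r_\pm:=m_\pm+k$. Consider the event that the $\frac13$-H\"older
seminorm of $B$ on $[-2,2]$ is at most $|k|^{1/6}$. On this event, integration
by parts shows that $\int_x^1e^{-2k(y-x)}dB(y)=O(|k|^{-1/6})$ for $x\in[0,1]$.
By contraction, the equation
\[
r(x)=-\int_x^1e^{-2k(y-x)}\big(dB(y)-r(y)^2dy\big)
\]
has a solution $r=O(|k|^{-1/6})$ on $[0,1]$. Then
$\tilde\psi(x):=\exp\int_0^x(r-k)$ solves $L\tilde\psi=z\tilde\psi$. Constancy
of the Wronskian gives
\[
r_+(0)-r(0)=r_+(1)\,\tilde\psi(1)\,\psi_+(1)/\psi_+(0).
\]
By \eqref{imm}, $|\psi_+(1)/\psi_+(0)|^2\le\im m_+(0)/\im m_+(1)$. By Lemma
\ref{Lem:local}, this ratio and $r_+(1)$ grow at most polynomially in $|k|$,
whereas $\tilde\psi(1)$ is exponentially small. So $r_+(0)=O(|k|^{-1/6})$, and
likewise $r_-(0)=O(|k|^{-1/6})$.

The complementary event has probability $O(|k|^{-N})$ for every $N$, and there
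we use the polynomial bounds of Lemma \ref{Lem:local}. With $s:=r_++r_-$ and
$g=1/(2k-s)$ we obtain
\[
r_\pm=o(1),\qquad 2kg=1+o(1),\qquad kg'=kg\,(r_+-r_-)=o(1).
\]
By \eqref{ric}, $2kr_\pm=-q\pm r_\pm'+r_\pm^2$, so that
$ks=-q+\partial_xo(1)+o(1)$. It remains to use the identities
\[
4k^3g=2k^2+ks+kgs^2,\qquad 8kh=-4k^2+2ks+2kg(r_+-r_-)^2,
\]
which follow from \eqref{alg}. \qed

The following computation uses the method of Frisch--Lloyd and Halperin
\cite{FL,Ha}.

\begin{Lemma}\label{Lem:mean}
\begin{itemize}
\item[(a)] For $z$ in a bounded subset of the upper half-plane and all $\zeta$
with $\im\zeta>0$, one has $|\E\,(\zeta+m_-(0))^{-1}|\le C/(1+|\zeta|)$.
\item[(b)] There is a continuous function $n$ such that, at $x=0$,
\[
\E\sum_\la\rho_\la\delta_\la=n(\la)\,d\la,\qquad
\E\sum_\la\kappa_\la\delta_\la
=\Big(\frac1{6\gamma(\la)}-\frac\la3\Big)n(\la)\,d\la .
\]
\end{itemize}
\end{Lemma}

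\emph{Proof.} Let $\im z>0$. The variables $m_\pm(0)$ are independent and have
the same law. Put $u(\xi):=\E\,e^{i\xi m_-(0)}$ for $\xi\ge0$. The process $m_-$
is stationary and adapted, and $dm_-=(z+m_-^2)dx-dB$. By It\^o's formula,
$u''=pu$ with $p(\xi):=z+i\xi/2$. Since $u$ is bounded and $u(0)=1$,
\[
u(\xi)=\frac{\Ai\big(2^{-1/3}e^{i\pi/6}\xi+2^{2/3}e^{-i\pi/3}z\big)}
{\Ai\big(2^{2/3}e^{-i\pi/3}z\big)} .
\]
The denominator has no zeros for $\im z\ge0$. So $u$ and $u'$ decay rapidly in
$\xi$, uniformly for bounded $z$. Claim $(a)$ follows from
$\E(\zeta+m_-)^{-1}=-i\int_0^\infty e^{i\xi\zeta}u\,d\xi$ and one integration by
parts.

In the same way, \eqref{alg} gives $\E g=i\int_0^\infty u^2$ and
$\E h=i\int_0^\infty u'^2$. Put
$a(z):=-iu'(0)=\frac12\frac d{dz}\log\Ai(2^{2/3}e^{-i\pi/3}z)$. Integrating the
identities
\begin{gather*}
(pu^2-u'^2)'=\tfrac i2u^2,\qquad(uu')'=u'^2+pu^2,\\
(p^2u^2-pu'^2)'=\tfrac i2(2pu^2-u'^2),
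\end{gather*}
we find
\[
\E g=-2(a^2+z),\qquad\E h=\tfrac13(2a-z\,\E g).
\]
Both functions extend analytically across $\R$. By \cite[9.2.11, 9.11.4]{DLMF},
$|\Ai(2^{2/3}e^{-i\pi/3}\la)|^2$ is a constant multiple of
$\int_0^\infty s^{-1/2}e^{-2\la s-s^3/6}ds$. Hence $\re a(\la)=-\gamma(\la)$,
with $\gamma$ given by \eqref{gamma}. On the real axis we therefore have
$\im\E g=4\gamma\im a$ and
$\im\E h=\big(\frac1{6\gamma}-\frac\la3\big)\im\E g$. Stieltjes inversion gives
$(b)$. \qed

The last lemma is a localization bound of a standard kind; for the negative
moments used in its proof compare \cite{CKM}.

\begin{Lemma}\label{Lem:loc}
For every compact interval $I$ there are $C,c>0$ such that
\[
\E\sum_{\la\in I}\psi_\la(0)^2\psi_\la(y)^2\le Ce^{-c|y|},\qquad y\in\R .
\]
\end{Lemma}

\emph{Proof.} By symmetry, let $y>0$. Let $T_z(y)$ be the transfer matrix from
$y$ to $0$. For $0<s<1$ put
\[
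A(y,z):=\sup\big\{\E\,|T_z(y)e|^{-s}:\ e\in\C^2,\ |e|=1\big\}.
\]
By independence, $A$ is submultiplicative in $y$.

For real $\la$, the support of the law of $T_\la(1)$ contains the transfer
matrices of all constant potentials. These include hyperbolic matrices and
irrational rotations. By Furstenberg's theorem
\cite[Part A, Chapters II, III]{BL}, $n^{-1}\E\log|T_\la(n)e|$ converges to a
positive limit, uniformly over real unit vectors $e$. Taking real and imaginary
parts, we find $y_0$ such that $\E\log|T_\la(y_0)e|\ge1$ for all complex unit
vectors $e$. The norm of $T_\la(y_0)$ has all moments, so expanding in $s$ gives
$A(y_0,\la)<1$ for small $s$. This inequality persists for $z$ near $\la$.

Let $I'$ be a compact interval containing $I$ in its interior. By compactness
and Jensen's inequality, there is $s$ such that $A(y,z)\le Ce^{-cy}$ for all $z$
near $I'$.

By \eqref{res} and Fatou's lemma, with $z=\la+i\eta$ in the integral,
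\[
\pi\sum_{\la\in I}|\psi_\la(0)|^{2-s}|\psi_\la(y)|^s\le
\liminf_{\eta\downarrow0}\int_{I'}\im g_z(0)\,
\Big|\frac{\psi_+(y)}{\psi_+(0)}\Big|^sd\la .
\]
Take expectations, and average first over the potential on $(-\infty,0)$. By
Lemma \ref{Lem:mean}$\,(a)$, this replaces $\im g_z(0)$ by at most
$C/(1+|m_+(0)|)$. So the expectation of the integrand is at most
$C\,\E(|\Psi(y)|/|\Psi(0)|)^s$, where $\Psi:=(\psi_+,\psi_+')$. The direction of
$\Psi(y)$ is independent of $T_z(y)$, so this is at most $CA(y,z)$. Thus
\[
\E\sum_{\la\in I}|\psi_\la(0)|^{2-s}|\psi_\la(y)|^s\le Ce^{-cy}.
\]
Finally, $\E\sum_{\la\in I}|\psi_\la(0)|^{2+s}|\psi_\la(y)|^{4-s}$ is bounded in
$y$, since $\sum_{\la\in I}\psi_\la(x)^2\le C|g_i(x)|$ by \eqref{herg}. The
Cauchy--Schwarz inequality completes the proof. \qed

\section{Appendix: Known results on white noise}

We record the two results about white noise on which the paper relies. The first
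summarizes the construction of the flow in \cite{KMV}.

\begin{Th}\label{Th:KMV}
Let $q_0$ have law $\mu$. There is a sequence of parameters $k\to\infty$, with
$|\arg k|\le\pi/4$ and $|\im k^2|$ bounded away from zero, for which the
following holds.
\begin{itemize}
\item[(i)] Equation \eqref{Hk} defines a global flow on
$H^{-1}(\R/2\ell\mathbb Z)$ which preserves white noise. Denote by
$q_{k,\ell}(t)$ the solution whose initial value is the $2\ell$-periodic
extension of $q_0|_{[-\ell,\ell]}$.
\item[(ii)] As $\ell\to\infty$ along a sequence, $q_{k,\ell}(t)$ converges to a
limit $q_k(t)$ with law $\mu$.
\item[(iii)] As $k\to\infty$, $q_k(t)$ converges to a limit $q(t)$ with law
$\mu$, whose paths are continuous with values in distributions. This limit is
the solution of \eqref{KdV}.
\end{itemize}
In (ii) and (iii), convergence holds in probability for each $t$, after pairing
with any test function.
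\end{Th}

The second result is due to Minami \cite{Mi}; see also Dumaz and Labb\'e
\cite{DL}.

\begin{Th}\label{Th:pp}
For $\mu$-almost every $q$, the operator $-\partial_x^2+q$ is in the limit point
case at $\pm\infty$. Its spectrum equals $\R$ and is pure point, with simple
eigenvalues.
\end{Th}

\end{document}
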